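\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\bL}{\mathbf L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[One-forms on ball quotients]{Wedge Products of One-Forms on Congruence Ball Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonconstant map from an $n$-dimensional compact congruence ball
quotient of simplest type to a simple abelian variety is surjective or
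has image of dimension at least $\lfloor n/60\rfloor$. For a generic CM
field of large degree it follows that any $k\leq n/60$ linearly
independent holomorphic one-forms have nonzero wedge product, at every
level. So there are no higher irrational pencils in this range.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A classical theorem of Castelnuovo and de Franchis says that two
independent holomorphic one-forms on a projective manifold have wedge
product zero only when both come from a curve. Catanese \cite{Cat}
extended this to any number of forms. If $k$ independent one-forms have
product zero, then the manifold maps onto a variety of dimension less
than $k$ whose irregularity exceeds its dimension. Such maps are called
higher irrational pencils.

We ask which congruence quotients of the complex $n$-ball carry them.
Kazhdan \cite{Kaz} showed that those of simplest type have one-forms
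when the level is deep enough. The known nonvanishing theorems for
products, due to Clozel \cite{Clo}, Venkataramana \cite{Ven} and Bergeron
\cite{Ber}, are virtual: the product is nonzero after the factors have
been moved by suitable Hecke translations. Likewise, the Albanese map is
an immersion on a suitable cover \cite{Eys}. These statements cannot
exclude a pencil, since a pencil persists in every cover. Koziarz and
Mok \cite{KM} excluded submersions onto ball quotients of lower
dimension, but fibrations with singular fibers do occur for small $n$;
see \cite{Der}. Here we prove nonvanishing with no translation of the
factors and no condition on the level.

Let $F$ be a totally real field of degree $d\geq2$, with real places
$\tau_1,\dots,\tau_d$, and let $E$ be a CM quadratic extension of $F$.
Let $V$ be a Hermitian space over $E$ of dimension $m=n+1$, of signature
$(n,1)$ at $\tau_1$ and definite at the other $\tau_j$. Put
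$G=\mathrm{SU}(V)$. Throughout, $X$ is the quotient of the $n$-ball by a
torsion-free lattice containing the image of a congruence subgroup of
$G(F)$. These are the compact congruence ball quotients of simplest
type. Our main result is the following.

\begin{theorem}\label{main}
If $f:X\to A$ is a nonconstant holomorphic map to a simple abelian
variety, then
\[
\dim f(X)\geq\min\bigl(\dim A,\lfloor n/60\rfloor\bigr).
\]
\end{theorem}

Let $2g(E)$ be the size of the smallest Galois orbit on the set of CM
types of $E$. If $E$ is generic, meaning that its Galois closure has
group $(\Z/2)^d\rtimes S_d$, then $g(E)=2^{d-1}$. If $E$ is cyclic of
$2$-power degree, then $g(E)=d$.

\begin{theorem}\label{wedge}
Suppose $k\leq n/60$ and $k\leq g(E)$. Then any $k$ linearly independent
holomorphic one-forms on $X$ have nonzero wedge product. Every compact
K\"ahler manifold of dimension less than $k$ dominated by $X$ has first
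Betti number zero.
\end{theorem}

Here domination is by a meromorphic map. For generic $E$ with
$2^{d-1}\geq n/60$ the second hypothesis is vacuous. The range of $k$ is
then optimal up to the constant $60$, because a product of $n+1$
one-forms is zero. We do not know how to remove the hypothesis
$k\leq g(E)$ for general $k$. For arbitrary $E$ we prove a weaker
conclusion in a wider range.

\begin{theorem}\label{irreg}
If $X$ dominates a compact K\"ahler manifold $Y$ with
$n\geq2\dim Y+2$, then $h^{1,0}(Y)\leq2^{d-1}\dim Y$.
\end{theorem}

The idea is the one that shows a product of power series to be nonzero:
look at leading terms. Since $X$ has no cusps, we expand along a
unipotent group that exists only at the finite places. The coefficients
of a $k$-fold product are sums over the orthogonal frames of a Hermitian
lattice of rank $k$. Even a leading coefficient is usually an infinite
sum. But the frames that occur in it are far apart, and one term
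outweighs all the others.

Section~\ref{sec-theta} recalls that one-forms are theta series, and
gives the inner product formula for their products.
Section~\ref{sec-fourier} defines the coefficients and derives the
relation they satisfy when a product vanishes. Section~\ref{sec-galois}
uses the rational structure on cohomology to find many coefficients of
the same size; this is where simplicity of $A$ enters.
Section~\ref{sec-frames} contains the archimedean estimate. We prove
theorems~\ref{main} and~\ref{wedge} in section~\ref{sec-main}, and
theorem~\ref{irreg} in section~\ref{sec-type}.

The two deep results that we quote are the description of $H^1(X)$ by
Bergeron, Millson and Moeglin \cite{BMM} and Liu \cite{Liu}, which rests
on the endoscopic classification for unitary groups, and Weil's Siegel
formula \cite{Weil}.

\section{Theta series}\label{sec-theta}

In this section we write products of one-forms as theta series and
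compute their inner products. Fix $k\geq2$ with $m>2k$. Let $\A$ be the
adeles of $F$, let $\psi$ be a nontrivial character of $\A/F$, and
choose $\delta\in E^\times$ with $\bar\delta=-\delta$.

If $W$ is a nondegenerate Hermitian space over $E$, then $V\otimes_EW$
is symplectic over $F$ under
$\tr_{E/F}(\delta\ip v{v'}\ip w{w'})$. Let
$S(W)=S_\infty(W)\otimes S_f(W)$ be the smooth vectors in the
irreducible unitary representation of its adelic Heisenberg group with
central character $\psi$. The group $G(\A)$ acts on $S(W)$ by the Weil
representation. Let $\Theta:S(W)\to\C$ be the theta functional, which in
a Schr\"odinger model is summation over rational points. An isometry
$\gamma:W\to W'$ induces a unique unitary operator
$R(\gamma):S(W)\to S(W')$ that intertwines the Heisenberg actions and
preserves $\Theta$. It commutes with $G(\A)$ and is a tensor product of
local operators. Both $S$ and $\Theta$ take orthogonal sums to tensor
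products.

Except in the proof of lemma~\ref{inner}, all spaces $W$ will be
positive definite at $\tau_1$. For a line $W$, the Fock model at
$\tau_1$ consists of polynomials in $z_0,\dots,z_n$, with $z_0$
belonging to the negative line of $V$. At the other real places we use
the vacuum vector $1$, which is $G$-invariant there. For
$\varphi\in S_f(W)$ put
\[
\theta(\varphi)=\sum_{i=1}^n\Theta\bigl(g(z_i\otimes1\otimes\varphi)\bigr)\,d\zeta_i
\qquad(g\in G(\A)),
\]
where the $d\zeta_i$ are the standard covectors at the center of the
ball. With the right sign of $\delta$, this is a $(1,0)$-form on a
congruence quotient.

\begin{theorem}[{\cite[\S7]{BMM}, \cite[\S4]{Liu}}]\label{bmm}
Every holomorphic one-form on $X$ is a finite sum of forms
$\theta(\varphi)$, for various lines $W$.
\end{theorem}

The cited results say that the automorphic representations contributing
to $H^1$ are theta lifts from Hermitian lines. This gives the statement
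above, because the $z_i\otimes1$ span the only occurrence of the
relevant $K_\infty$-type in the Fock spaces.

Suppose $\bL=(L_1,\dots,L_r)$ is an orthogonal decomposition of $W$ into
lines, and $\varphi_a\in S_f(L_a)$. The coefficient of
$d\zeta_1\wedge\dots\wedge d\zeta_r$ in
$\theta(\varphi_1)\wedge\dots\wedge\theta(\varphi_r)$ is
\begin{equation}\label{product}
\sqrt{r!}\;\Theta\bigl(g(\Omega_\bL\otimes\varphi_1\otimes\dots\otimes\varphi_r)\bigr),
\qquad
\Omega_\bL=\frac{\det(z_{ia})_{1\leq i,a\leq r}}{\sqrt{r!}}\otimes1 .
\end{equation}
Here $z_{ia}$ is the variable $z_i$ for $L_a$. The vector
$\Omega_\bL\in S_\infty(W)$ has length one and is alternating in the
$L_a$.

At a real place $\tau$ where $W$ has signature $(p,q)$, the
decomposition $\bL$ splits $W_\tau$ into positive and negative parts. So
it gives a point of the symmetric space $D_\tau$ of $U(p,q)$. We realize
$D_\tau$ as the $p\times q$ matrices $Z$ of operator norm $\|Z\|<1$.
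Given a second decomposition $\bL'$, move one of the two points to $0$,
and write the singular values of the other as
$\tanh r_{\tau1}\geq\tanh r_{\tau2}\geq\cdots$. Define
\[
H(\bL,\bL')=\prod_\tau\prod_a\cosh^2r_{\tau a}.
\]
Then
\begin{equation}\label{overlap}
|\ip{\Omega_\bL}{\Omega_{\bL'}}|=H(\bL,\bL')^{-m/2}.
\end{equation}
Indeed, at $\tau_1$ the compact group $U(W_{\tau_1})$ acts on
$\det(z_{ia})$ by a character. At any other place the two vectors are
Gaussians. They differ by a hyperbolic rotation through $r_{\tau a}$ in
$m$ pairs of variables for each $a$, and each pair contributes
$1/\cosh r_{\tau a}$.

\begin{lemma}\label{inner}
Let $W$ and $W'$ have the same dimension $r\leq k$, and let
$\Phi\in S(W)$ and $\Phi'\in S(W')$. Then
\[
\int_{G(F)\backslash G(\A)}\Theta(g\Phi)\overline{\Theta(g\Phi')}\,dg
=\sum_{\gamma:W\to W'}\ip{R(\gamma)\Phi}{\Phi'} .
\]
The measure has mass one, and the sum over isometries converges
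absolutely. In particular the integral is zero if $W\not\cong W'$.
\end{lemma}

\begin{proof}
For a Hermitian space $Q$ and $\Psi\in S(Q)$ write
$I_Q(\Psi)=\int\Theta(g\Psi)\,dg$. The left side is
$I_Q(\Phi\otimes\bar\Phi')$ for $Q=W\oplus(-W')$.

If $W\cong W'$ then $Q$ is split, and this is the doubling calculation
of Rallis; compare \cite{Li}. Since $m>2r$, Weil's formula \cite{Weil}
equates the theta integral with the absolutely convergent Siegel
Eisenstein series, a sum over the maximal isotropic subspaces of $Q$.
Since $W$ is anisotropic, these are the graphs of the isometries
$\gamma$, and the term for $\gamma$ is $\ip{R(\gamma)\Phi}{\Phi'}$. It
makes no difference whether one integrates over $G$ or $U(V)$. The
reason is that the stabilizer of any $r$ vectors of $V$ is the unitary
group of a nonzero subspace, so by unfolding the integral against a
nontrivial character of the determinant is zero.

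It remains to show that $I_Q=0$ when $Q$ is not split and has even
dimension $e<m$. We use induction on $e$, together with Rallis's tower
argument and a Hecke relation of Eichler's type. Extend the Weil
representation to a representation $\omega$ of
$U(V)(\A)\times U(Q)(\A)$ by choosing splitting characters \cite{Kud},
and put $f(g,h)=I_Q(\omega(g,h)\Psi)$.

Consider the parabolic subgroup of $U(Q)$ stabilizing an isotropic
subspace $J$ of dimension $a>0$. In the associated mixed model, $\Theta$
is a sum over $V^a$. Averaging over the center of the unipotent radical
keeps only the tuples with zero Gram matrix. As $V$ is anisotropic, only
the zero tuple remains. So this average of $f$ is a value of
$I_{J^\perp/J}$, which vanishes by induction. Thus $f$ is cuspidal in
$h$. It has uniformly moderate growth, and $U(V)(F)\backslash U(V)(\A)$
is compact, so $M=\sup|f|$ is finite.

Choose a place $v$ split in $E$, with large residue field $\mathbb F_q$,
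at which $\Psi$ is the characteristic function $\Psi_v$ of the integral
$m\times e$ matrices. For a hyperplane $P\subset\mathbb F_q^m$, let
$\Psi_P$ be the characteristic function of the integral matrices whose
reduction has image in $P$. For a line $\ell\subset\mathbb F_q^e$, let
$\Psi_\ell$ be that of the integral matrices whose reduction kills
$\ell$. Write $[j]=(q^j-1)/(q-1)$. A reduction of rank $\rho$ is counted
by $[m-\rho]$ hyperplanes and $[e-\rho]$ lines, so
\[
\sum_P\Psi_P=q^{m-e}\sum_\ell\Psi_\ell+[m-e]\,\Psi_v .
\]
Up to scalars of modulus one, $\Psi_P$ is $q^{-e/2}$ times a translate
of $\Psi_v$ by $U(V)(F_v)$, and $\Psi_\ell$ is $q^{-m/2}$ times a
translate by $U(Q)(F_v)$. The $\Psi_P$ are permuted transitively by a
subgroup of $G(F_v)$, so $I_Q\circ\omega(g,h)$ takes the same value on
all of them. Therefore
\[
[m]\,q^{-e/2}M\leq\bigl([e]\,q^{m/2-e}+[m-e]\bigr)M .
\]
The three terms have orders $q^{m-1-e/2}$, $q^{m/2-1}$ and $q^{m-e-1}$.
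Since $0<e<m$, taking $q$ large gives $M=0$.
\end{proof}

\section{Fourier coefficients at finite places}\label{sec-fourier}

We now attach coefficients to a one-form, and translate the vanishing of
a product into linear relations among them.

By theorem~\ref{bmm}, a basis of $H^{1,0}(X)$ can be written using a
finite set of pairwise nonisometric lines $\langle w\rangle$, with $w$
in a set $\cW\subset F^\times$. Fix a lattice in $V$. Choose a finite
set $T$ of finite places of $F$, containing those over $2$, outside
which $E/F$ and $\psi$ are unramified, $\delta$ and the $w$ are units,
the lattice is self-dual, and all the vectors $\varphi$ used are the
standard unit vectors fixed by the self-dual lattices. A subscript $T$
indicates the product of the completions at $T$. Put
\[
\cS=\bigoplus_{w\in\cW}S_T(\langle w\rangle).
\]
Using the standard vectors outside $T$, we obtain a form
$\theta(\varphi)$ for each $\varphi=(\varphi_w)\in\cS$, and
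$H^{1,0}(X)\subset\theta(\cS)$.

Let $\cO$ be the ring of $T$-integers of $E$, and $\cO^1$ its group of
elements of norm one. A \emph{line lattice} is a Hermitian $\cO$-module
$\cO e$ with $\ip ee\in\cW$. A \emph{lattice} $\Lambda$ is an orthogonal
sum of line lattices, and a \emph{frame} of $\Lambda$ is any way of
writing it as such a sum, without regard to order. We apply the notation
of section~\ref{sec-theta} to the $E$-spans, choosing an order for each
frame. For two line lattices $L=\cO e$ and $L'=\cO e'$ in $\Lambda$ put
\[
t(L,L')=\frac{\ip e{e'}\ip{e'}e}{\ip ee\ip{e'}{e'}}\in F .
\]
This is integral outside $T$. We write
$|\cdot|_T=\prod_{v\in T}|\cdot|_v$. By the product formula,
\begin{equation}\label{prodformula}
\text{if $t\neq0$ is integral outside $T$ and $|t|_T\leq1$, then
$|\Nm_{F/\Q}t|\geq1$.}
\end{equation}

Because $m>2k$, at each finite place $V$ is the sum of $k$ hyperbolic
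planes and a space $V_0$. In the corresponding mixed model,
$S_T(\Lambda)$ is the space of locally constant compactly supported
functions on $\Lambda_T^k$, with values in the Heisenberg representation
$S^0(\Lambda)$ of $V_0\otimes\Lambda_T$. An isometry acts by
substitution in the argument and by a unitary operator on the values.
The group $G(F_T)$ has a unipotent subgroup $N$, isomorphic to the
$k\times k$ Hermitian matrices over $E_T$, such that $b\in N$ acts by
multiplication by $\psi(\tr b\nu(x))$. Here $\nu(x)$ is the Gram matrix
of $x\in\Lambda_T^k$.

Call $x$ \emph{regular} if its $k$ entries span $\Lambda_T$ over $E_T$.
The group $\mathrm{GL}_k(E_T)$ acts on $\Lambda_T^k$, commuting with
isometries, and its open subgroups have open orbits on regular points.
Whenever finitely many $\varphi\in\cS$ are under discussion, $\cK$
denotes a compact open subgroup of $\mathrm{GL}_k(E_T)$ under which they
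are invariant as functions.

An isometry $\gamma$ of line lattices carries $\Omega$ and the standard
vector outside $T$ to multiples of the corresponding vectors. We absorb
these scalars into the component $R_T(\gamma)$. For a line lattice
$L\cong\langle w\rangle$ and a regular $x\in L_T^k$, define
\[
\hat\varphi(x)=\sum_{\gamma:\langle w\rangle\to L}
\bigl(R_T(\gamma)\varphi_w\bigr)(x)\ \in S^0(L).
\]
The sum is over $\cO$-isometries. It is finite, since $\cO^1$ has only
finitely many elements in a bounded subset of $E_T$. We refer to such a
pair $(L,x)$ simply as a \emph{point}. The function $\hat\varphi$ is
$\cK$-invariant, and $\nu$ is bounded on its support. For points
$x_1,\dots,x_r$ and given $\varphi_1,\dots,\varphi_r$, put
\[
B(x_1,\dots,x_r)=\sum_{\sigma\in S_r}\sgn(\sigma)\,
\hat\varphi_{\sigma1}(x_1)\otimes\dots\otimes\hat\varphi_{\sigma r}(x_r).
\]

\begin{lemma}\label{relation}
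Suppose $r\leq k$ and
$\theta(\varphi_1)\wedge\dots\wedge\theta(\varphi_r)=0$. Let $\Lambda$
be a lattice of rank $r$ and let $x\in\Lambda_T^k$ be regular. For each
frame $\bL$ of $\Lambda$ put
$v_\bL=B(x_{L_1},\dots,x_{L_r})\in S^0(\Lambda)$, where $x_L$ is the
orthogonal projection of $x$ to $L_T^k$. Then the norms $\|v_\bL\|$ are
bounded, and for every frame $\bL_0$,
\[
\|v_{\bL_0}\|\leq\sum_{\bL\neq\bL_0}H(\bL,\bL_0)^{-m/2}\,\|v_\bL\| .
\]
\end{lemma}

\begin{proof}
Expand the product by \eqref{product}. Pair it with the theta series of
$\Omega_{\bL_0}\otimes\varphi'$, where $\varphi'\in S_T(\Lambda)$ and the
vectors outside $T$ are standard. By lemma~\ref{inner} we obtain an
absolutely convergent sum with value zero. It is indexed by
$(w_1,\dots,w_r)\in\cW^r$ and the $E$-isometries $\gamma$ from
$\bigoplus\langle w_i\rangle$ to $\Lambda\otimes E$.

We first remove the $\gamma$ that are not $\cO$-isometries. At
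$v\notin T$ the standard vector is supported on $\Lambda_v^k$. Restrict
it to the tuples that generate $\Lambda_v$, and divide by the measure of
that set. Using this as test vector leaves the term for $\gamma$
unchanged if $\gamma$ identifies the two lattices at $v$. Otherwise it
kills the term, because an inclusion of self-dual lattices is an
equality. Doing this at more and more places, and using dominated
convergence, we find that the sum over $\cO$-isometries alone is zero.

An $\cO$-isometry is the same as an ordered frame $\bL$ together with
isometries $\gamma_i:\langle w_i\rangle\to L_i$. Its term is
\[
\epsilon_\bL\,\ip{\Omega_\bL}{\Omega_{\bL_0}}\,
\Bigl\langle\bigotimes_iR_T(\gamma_i)\varphi_{i,w_i},\ \varphi'\Bigr\rangle .
\]
Here $\epsilon_\bL$ comes from the standard vectors, has modulus one,
and does not depend on the order. Take $\varphi'$ to be $v_{\bL_0}$ times
the characteristic function of the $\cK$-orbit of $x$. The functions
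paired with it are constant on this orbit. Sum over the $\gamma_i$, and
then over the orderings, remembering that $\Omega_\bL$ is alternating.
The result is
\[
\sum_\bL\epsilon_\bL\,\ip{\Omega_\bL}{\Omega_{\bL_0}}\,\ip{v_\bL}{v_{\bL_0}}=0,
\]
and \eqref{overlap} gives the inequality.

For boundedness it is enough to bound the number of nonzero terms making
up $v_\bL$. Let $\Lambda_x$ be the compact open module spanned by the
entries of $x$ over the integers of $E_T$. If $\gamma$ contributes, then
$\gamma^{-1}\Lambda_x$ has fixed volume and lies in a fixed compact set.
So there are finitely many possibilities for it, independent of $\bL$.
Two $\gamma$ with the same ordered frame and the same
$\gamma^{-1}\Lambda_x$ differ by an element of $(\cO^1)^r$ whose entries
are integral at $T$. These entries are roots of unity in $E$.
\end{proof}

\begin{lemma}\label{faithful}
We have $\theta(\varphi)=0$ if and only if $\hat\varphi(x)=0$ at all
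points $x$.
\end{lemma}

\begin{proof}
A line lattice has only one frame, so ``only if'' is the case $r=1$ of
lemma~\ref{relation}. For the converse, lemma~\ref{inner} expresses the
squared norm of each coefficient of $\theta(\varphi)$ as a sum over $w$
and over the $u\in E$ of norm one. Group the terms into cosets of
$\cO^1$. Each coset contributes a multiple of
\[
\sum_{u\in\cO^1}\ip{R_T(u)\varphi_w}{\varphi'}
=\int\ip{\hat\varphi(x)}{\varphi'(x)}\,dx
\]
for some $\varphi'$. To justify the interchange, note that the
valuations at $T$ map $\cO^1$ to a lattice with finite kernel, and that
for compact $C\subset E_T^k$ the volume of $uC\cap C$ decays
exponentially in these valuations. Almost every $x$ is regular, so the
integral is zero.
\end{proof}

We may therefore write $\alpha(x)$ for $\hat\varphi(x)$ when
$\alpha=\theta(\varphi)$. Let $U\subset\theta(\cS)$ be a
finite-dimensional space. A \emph{coefficient of $U$ at $x$} is a linear
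functional $\alpha\mapsto\ip{\alpha(x)}{y}$ on $U$, with $y\in S^0(L)$.
The \emph{support} $\Sigma(U)$ is the set of points at which $U$ has a
nonzero coefficient. For $k$ points we put
\[
\Delta(x_1,\dots,x_k)=\det\bigl(\nu(x_1)+\dots+\nu(x_k)\bigr)\in F_T .
\]
If $x_i=e_i\otimes a_i$ with $a_i\in E_T^k$, then
\begin{equation}\label{delta}
\Delta=\Nm_{E/F}\bigl(\det(a_1,\dots,a_k)\bigr)\prod_i\ip{e_i}{e_i}.
\end{equation}
On any nonempty $\cK^k$-invariant subset of $\Sigma(U)^k$, the function
$|\Delta|_T$ attains a positive maximum. It is not identically zero
because $\cK$-orbits are open. The maximum is attained because $\Delta$
lies in a fixed fractional ideal, so that the nonzero values of
$|\Delta|_T$ are a constant divided by positive integers. The tuples
where the maximum is attained play the role of leading terms.

\section{Galois conjugation of coefficients}\label{sec-galois}

A leading tuple is useful only if the coefficients at its $k$ points can
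be chosen linearly independent. The following lemma will let us arrange
this.

\begin{lemma}\label{galois}
Let $U_\Q\subset H^1(X,\Q)$ be an irreducible Hodge substructure, with
$(1,0)$-part $U$, and let $x_0\in\Sigma(U)$. Then $U^*$ is spanned by the
coefficients at those points $x$ for which
$\nu(x)=\varepsilon\,\nu(x_0)$ with $\varepsilon\in\hat\Z^\times$.
\end{lemma}

\begin{proof}
The group $G(\A_f)$ acts smoothly on the direct limit of $H^1$ over all
congruence quotients. It preserves the rational structure and the Hodge
decomposition. For a Hermitian matrix $\nu$ over $E_T$, let $K(\nu)$ be
the set of $\xi\in U_\Q\otimes\C$ such that
\begin{equation}\label{average}
\int_{N_0}\psi(-\tr b\nu)\,b\cdot\xi\;db=0
\end{equation}
for some compact open subgroup $N_0\subset N$, and hence for all larger
ones. This is a subspace, compatible with the Hodge decomposition. Up to
a constant, the integral is a finite sum of translates of $\xi$ with
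roots of unity as coefficients. So $\sigma\in\Aut(\C)$ carries $K(\nu)$
to $K(\varepsilon\nu)$, where $\varepsilon$ is the value of the
cyclotomic character at $\sigma$. It follows that
$\bigcap_\varepsilon K(\varepsilon\nu)$ is the complexification of a
rational Hodge substructure of $U_\Q$.

Suppose $\nu$ has rank one at every place of $T$. We claim that
$\alpha\in U$ lies in $K(\nu)$ if and only if $\alpha(x)=0$ whenever
$\nu(x)=\nu$. If $\alpha=\theta(\varphi)$, then the left side of
\eqref{average} is a positive multiple of $\theta(\chi\varphi)$. Here
$\chi$ is the characteristic function of the set where
$\nu(x)\in\nu+N_0^\perp$. These cosets form a neighborhood basis of
$\nu$. By lemma~\ref{faithful}, $\alpha\in K(\nu)$ if and only if
$\alpha(x)=0$ at all points with $\nu(x)$ close enough to $\nu$. But
$\alpha(x)$ is $\cK$-invariant, and the $\cK$-orbit of $\nu$ is open
among the Hermitian matrices of rank one. This proves the claim.

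Now take $\nu=\nu(x_0)$. By the claim, $K(\nu)$ does not contain $U$. By
irreducibility, $\bigcap_\varepsilon K(\varepsilon\nu)=0$. By the claim
again, no nonzero element of $U$ is killed by all the coefficients in
the statement.
\end{proof}

\section{Separation of frames}\label{sec-frames}

The goal of this section is an estimate that depends on neither the
fields nor the lattice.

\begin{theorem}\label{packing}
Suppose $m>60k$. Let $P$ be a set of frames of a lattice of rank $k$.
Suppose that for all lines $L$ and $L'$ belonging to frames in $P$,
either $t(L,L')=0$ or $|\Nm_{F/\Q}t(L,L')|\geq1$. Then for every
$\bL_0\in P$,
\[
\sum_{\bL\in P-\{\bL_0\}}H(\bL,\bL_0)^{-m/2}<\tfrac12 .
\]
\end{theorem}

Give $D=\prod_\tau D_\tau$ the distance $\max_\tau r_{\tau1}$, in the
notation of section~\ref{sec-theta}, with $r_{\tau1}=0$ when $D_\tau$ is
a point. This satisfies the triangle inequality, because
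$e^{2r_{\tau1}}$ is the largest ratio of the two positive definite
majorants of the Hermitian form. Define $\rho>0$ by $\cosh4\rho=2$. Then
\[
\tanh^2\rho=\frac{\sqrt{3/2}-1}{\sqrt{3/2}+1}>\frac1{10}.
\]

\begin{lemma}\label{apart}
Distinct frames $\bL,\bL'\in P$ have distance at least $2\rho$ in $D$,
and $H(\bL,\bL')\geq(3/2)^d$.
\end{lemma}

\begin{proof}
Some line $L$ of $\bL$ is not a line of $\bL'$, so at least two of the
numbers $t_j=t(L,L'_j)$ are nonzero, say $t_1$ and $t_2$. At a real place
$\tau$, the sum $\sum_j|\tau t_j|$ is the value of the majorant of
$\bL'$ on a vector of $L_\tau$ of norm $\pm1$. This vector lies in the
positive or the negative part for $\bL$, so the value is at most
$\cosh2r_{\tau1}$. Hence
\[
\prod_\tau\cosh2r_{\tau1}\geq\prod_\tau2|\tau(t_1t_2)|^{1/2}\geq2^d .
\]
So some factor is at least $2$, which is the first assertion. By
H\"older's inequality,
$H\geq\prod_\tau\frac12(1+\cosh2r_{\tau1})\geq(3/2)^d$.
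\end{proof}

\begin{lemma}\label{mass}
Let $p+q=k$ and $s=28k$. Give the $p\times q$ matrices with $\|Z\|<1$
the probability measure with density proportional to
$\det(1-ZZ^*)^{s-k}$. Then $\|Z\|<\tanh\rho$ with probability at least
$2/3$.
\end{lemma}

\begin{proof}
We may assume $p,q>0$. This measure is the distribution of a $p\times q$
corner of a Haar-random element of $U(s)$; see \cite{Col}. Write
$(a)_k=a(a+1)\cdots(a+k-1)$. A coordinate of a random unit vector in
$\C^a$ has $2k$th absolute moment $k!/(a)_k$. Let $u\in\C^q$ and
$v\in\C^p$ be random unit vectors. Averaging $|\ip{Zu}v|^{2k}$ over $Z$
gives $k!/(s)_k$. Averaging it over $u$ and $v$ gives at least
$\|Z\|^{2k}k!^2/\bigl((p)_k(q)_k\bigr)$. Therefore the mean of
$\|Z\|^{2k}$ is at most
\[
\frac{(p)_k(q)_k}{k!\,(s)_k}\leq\frac{k^{2k}}{k!\,s^k}
\leq\frac13\Bigl(\frac e{28}\Bigr)^k<\frac13\,10^{-k}.
\]
We used that the $2k$ factors of $(p)_k(q)_k$ have mean less than $k$,
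and that $k!\geq3(k/e)^k$ for $k\geq2$. Markov's inequality finishes the
proof.
\end{proof}

\begin{proof}[Proof of theorem~\ref{packing}]
This is the usual mean value estimate for a Poincar\'e series. The
function $H$ extends to $D\times D$ as the product of the invariant
functions
\[
h(Z,Z_0)=\frac{|\det(1-ZZ_0^*)|^2}{\det(1-ZZ^*)\det(1-Z_0Z_0^*)} .
\]
The invariant measure on $D_\tau$ is $\det(1-ZZ^*)^{-k}dZ$. Put $s=28k$,
and scale the invariant measure on $D$ so that $H(\cdot,\bL_0)^{-s}$ has
integral one.

Given $\bL\in P$, move it to the origin. On each factor,
\[
h(Z,Z_0)^{-s}=h(0,Z_0)^{-s}\,h(Z,0)^{-s}\,|\det(1-ZZ_0^*)|^{-2s}.
\]
By subharmonicity, the last factor has mean at least $1$ over each
circle $e^{i\phi}Z$. So by lemma~\ref{mass}, the integral of
$H(\cdot,\bL_0)^{-s}$ over the open ball of radius $\rho$ about $\bL$ is
at least $(2/3)^dH(\bL,\bL_0)^{-s}$. By lemma~\ref{apart} these balls
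are disjoint. Hence
\[
\sum_{\bL\in P}H(\bL,\bL_0)^{-s}\leq(3/2)^d .
\]
Finally, $m/2-s>2k\geq4$, and $H(\bL,\bL_0)\geq(3/2)^d$ for
$\bL\neq\bL_0$. So the sum in the theorem is at most
$(2/3)^{3d}<\frac12$.
\end{proof}

\section{The main theorem}\label{sec-main}

We can now combine the three preceding sections.

\begin{proof}[Proof of theorem~\ref{main}]
Let $k=\min(\dim A,\lfloor n/60\rfloor)$. There is nothing to prove
unless $k\geq2$. Since $A$ is simple and $f$ is nonconstant, $f^*$
embeds $H^1(A,\Q)$ as an irreducible Hodge substructure of $H^1(X,\Q)$.
Its $(1,0)$-part $U$ has dimension at least $k$. Suppose that
$\dim f(X)<k$. Then the product of any $k$ elements of $U$ is zero.

Choose $(x_1,\dots,x_k)\in\Sigma(U)^k$ maximizing $|\Delta|_T$. By
\eqref{delta}, multiplying a matrix $\nu(x_i)$ by
$\varepsilon\in\hat\Z^\times$ multiplies $\Delta$ by $\varepsilon$, and
so does not change $|\Delta|_T$. By lemma~\ref{galois} we may therefore
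replace the $x_i$, one at a time, so that there are linearly independent
coefficients $\lambda_1,\dots,\lambda_k$ of $U$ at $x_1,\dots,x_k$.
Choose $\alpha_j=\theta(\varphi_j)\in U$ with
$\det(\lambda_i(\alpha_j))\neq0$. Then $B(x_1,\dots,x_k)\neq0$.

Let $\Lambda$ be the orthogonal sum of the line lattices of the $x_i$,
and let $x=x_1+\dots+x_k\in\Lambda_T^k$. It is regular because
$|\Delta|_T>0$. Form the vectors $v_\bL$ of lemma~\ref{relation}, and
let $P$ be the set of frames with $v_\bL\neq0$. It is not empty. For
every line $L$ of every frame in $P$, the point $x_L$ lies in
$\Sigma(U)$.

Let $L$ be such a line and let $\bL'\in P$. We have
$\Delta(x_{L'_1},\dots,x_{L'_k})=\det\nu(x)$, so this tuple also attains
the maximum. Write $L=\cO e$ and $x=\sum e'_j\otimes a_j$. Then
\[
x_L=e\otimes\sum_j\frac{\ip{e'_j}e}{\ip ee}\,a_j .
\]
By \eqref{delta}, replacing $x_{L'_j}$ by $x_L$ multiplies $\Delta$ by
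$t(L,L'_j)$. Maximality gives $|t(L,L'_j)|_T\leq1$. By
\eqref{prodformula}, $P$ satisfies the hypothesis of
theorem~\ref{packing}.

Let $M=\sup\|v_\bL\|$, which is finite and positive, and choose $\bL_0$
with $\|v_{\bL_0}\|>M/2$. Lemma~\ref{relation} and
theorem~\ref{packing} give $\|v_{\bL_0}\|<M/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{wedge}]
By \cite[Theorem~1.1 and \S4]{Liu}, $\Alb X$ is an isogeny factor of a
product of CM abelian varieties, attached to Hecke characters of $E$
whose infinity types are CM types of $E$. Over $\C$, each of these is
isogenous to a power of the simple abelian variety of the reflex type.
That variety has dimension half the degree of the reflex field, which is
half the size of the Galois orbit of the type. So every nonzero simple
quotient of $\Alb X$ has dimension at least $g(E)\geq k$.

Any nonconstant map from $X$ to a complex torus can be composed with a
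projection from the subtorus it generates to such a quotient. By
theorem~\ref{main}, its image has dimension at least $k$. If $X$
dominates $Y$ and $b_1(Y)>0$, we apply this to $X\to\Alb Y$, which is
holomorphic, and find $\dim Y\geq k$. This is the second assertion. The
first follows from it by Catanese's theorem
\cite[Theorem~1.14]{Cat}, stated in the introduction.
\end{proof}

\section{Forms of a single type}\label{sec-type}

We close with a case in which the leading coefficient has just one term.
The \emph{type} of $w\in\cW$ is its vector of signs at the real places.
There are at most $2^{d-1}$ types, since $\tau_1w>0$. By
lemma~\ref{inner}, $\theta(\cS)$ is the orthogonal sum of the subspaces
coming from the various types.

\begin{theorem}\label{single}
If $n\geq2k$, then any $k$ linearly independent elements of
$\theta(\cS)$ of the same type have nonzero wedge product.
\end{theorem}

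\begin{proof}
Suppose the product is zero, and let $U$ be the span of the forms. Call
$(x_1,\dots,x_k)$ \emph{admissible} if $B(x_1,\dots,x_k)\neq0$.
Equivalently, some coefficients at the $x_i$ form a basis of $U^*$.
Admissible tuples exist by lemma~\ref{faithful}. Choose one maximizing
$|\Delta|_T$, and define $\Lambda$, $x$ and $P$ as in
section~\ref{sec-main}. Now $\Lambda$ is definite at every real place.
We will show that $P$ has only one element, which contradicts
lemma~\ref{relation}.

A \emph{marked frame} is a frame $\bL\in P$ with a basis
$\lambda_1,\dots,\lambda_k$ of $U^*$, where $\lambda_i$ is a coefficient
at $x_{L_i}$. If $P$ has more than one element, choose two marked frames
with $\bL\neq\bL'$ that share as many pairs $(L_i,\lambda_i)$ as
possible. Write
\[
e_i=\sum_jg_{ij}e'_j,\qquad\lambda_i=\sum_jc_{ij}\lambda'_j ,
\]
and delete from $g$ and $c$ the rows and columns of the shared pairs.
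Both matrices remain invertible.

Suppose that some proper nonempty minors $\det g_{IJ}$ and
$\det c_{IJ}$ are both nonzero. Replacing the $x_{L'_j}$ with $j\in J$ by
the $x_{L_i}$ with $i\in I$ then gives an admissible tuple. It
multiplies $\Delta$ by
\[
t=\Nm_{E/F}(\det g_{IJ})\prod_{j\in J}\ip{e'_j}{e'_j}\Big/\prod_{i\in I}\ip{e_i}{e_i} .
\]
By maximality and \eqref{prodformula}, $|\Nm_{F/\Q}t|\geq1$. But at each
real place, $t$ is the squared modulus of a minor of a unitary matrix.
So $t=1$, which means that
$\bigoplus_{i\in I}L_i=\bigoplus_{j\in J}L'_j$. The replacement
therefore produces a marked frame. It shares more pairs with each of the
two given ones than they share with each other, and its frame differs
from at least one of theirs. This contradicts our choice.

So there are no such minors. By lemma~\ref{monomial} below, applied
after embedding $E$ in $\C$, the matrix $g$ is monomial. Then
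$\bL=\bL'$, a contradiction.
\end{proof}

\begin{lemma}\label{monomial}
Let $g$ and $c$ be invertible complex matrices of the same size, with
$\det g_{IJ}\det c_{IJ}=0$ for all proper nonempty $I$ and $J$ of equal
size. Then $g$ is monomial.
\end{lemma}

\begin{proof}
Let $y$ be an invertible diagonal matrix. By the Cauchy--Binet formula,
all proper principal minors of $gyc^{\mathsf T}$ vanish. The directed
graph of its nonzero entries contains a cycle, by invertibility. A
shortest cycle has no chords, so its vertex set gives a nonzero
principal minor. Hence it passes through every vertex, and
$gyc^{\mathsf T}$ is monomial. So
$gyg^{-1}=(gyc^{\mathsf T})(gc^{\mathsf T})^{-1}$ is monomial for all
$y$, and by connectedness it is diagonal. Thus $g$ normalizes the
diagonal torus.
\end{proof}

\begin{proof}[Proof of theorem~\ref{irreg}]
We may assume $\dim Y>0$. Put $k=\dim Y+1$, and let $U$ be the pullback
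of $H^{1,0}(Y)$. The product of any $k$ elements of $U$ is zero. Order
the types lexicographically as elements of $\Z^d$, and choose a basis of
$U$ whose components of highest type are linearly independent. If
$\dim U>2^{d-1}(k-1)$, then $k$ of these components have the same type
$s$.

Expand the product of the corresponding $k$ basis elements according to
types. The sum of the types in a term records the signatures of its
Hermitian space, so by lemma~\ref{inner} terms with different sums are
orthogonal. The only term with sum $ks$ is the product of the highest
components. That product must therefore vanish, contrary to
theorem~\ref{single}.
\end{proof}

\end{document}
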